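\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The local Dirichlet integral and stable rank]{The local Dirichlet integral and the stable rank of multiplier algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the multiplier algebra of the Dirichlet space has Bass stable rank one. The same holds for every Dirichlet space with a harmonic or superharmonic weight. Both results follow from a pointwise form of Treil's theorem: a corona pair $(f,g)$ admits a bounded $h$ such that $f+hg$ is invertible and the local Dirichlet integral of $h$ is dominated, at every point of the closed disc, by those of $f$ and $g$. The proof does not use Treil's theorem or Carleson contours. It also gives the growth of the best constants, up to logarithmic factors in the exponent.
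\end{abstract}

\maketitle

\section{Introduction and main results}

The purpose of this paper is to compute the Bass stable rank of the multiplier algebra of the Dirichlet space. We show that it equals one, and we derive this from a pointwise inequality between local Dirichlet integrals.

Let $\D$ be the unit disc, $\T$ the unit circle and $m$ the normalized arc measure. The local Dirichlet integral of $f\in H^2$ at $\zeta\in\overline\D$ is
\[
\cD_\zeta(f):=\inf_{c\in\C}\int_\T\frac{|f(\xi)-c|^2}{|\xi-\zeta|^2}\,dm(\xi)\in[0,\infty].
\]
When it is finite, the infimum is attained at $c=f(\zeta)$, understood as a radial limit if $\zeta\in\T$. A finite positive Borel measure $\mu$ on $\overline\D$ defines the Hilbert space $\cD(\mu)$ of those $f\in H^2$ for which
\[
\|f\|_\mu^2:=\|f\|_{H^2}^2+\int_{\overline\D}\cD_\zeta(f)\,d\mu(\zeta)<\infty .
\]
The choice $\mu=0$ gives $H^2$, and $\mu=m$ gives the classical Dirichlet space $\cD$. Measures on $\T$ give the harmonically weighted spaces of Richter \cite{Ri,RS}. General measures give the superharmonically weighted spaces of Aleman \cite{Al}, among them the spaces $\cD_\alpha$ with weight $(1-|z|^2)^\alpha$, $0<\alpha<1$; see also \cite{BEEH,Primer}. We write $\cM(\cD(\mu))$ for the algebra of multipliers and $\|\cdot\|_{\cM}$ for the multiplier norm, which dominates the supremum norm.

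A commutative unital ring $\cA$ has \emph{stable rank one} \cite{Ba} if, whenever $f\cA+g\cA=\cA$, there is $h\in\cA$ such that $f+hg$ is invertible. In other words, a solvable B\'ezout equation $af+bg=1$ can be solved with $a$ invertible. The disc algebra has this property, by Jones, Marshall and Wolff \cite{JMW} and by Corach and Su\'arez \cite{CS}. The much harder case of $H^\infty$ was settled by Treil \cite{Tr}.

For multipliers of Dirichlet spaces, the B\'ezout equation itself is well understood. The corona theorem for $\cM(\cD)$ is due to Tolokonnikov \cite{To}, with further proofs and extensions by Xiao \cite{Xi} and Trent \cite{Trent}. Luo \cite{L2} proved it for $\cM(\cD(\mu))$. Luo \cite{L1} also showed that $\cM(\cD(\mu))$ has stable rank one when $\mu$ is a finite sum of point masses on $\T$. To our knowledge, the stable rank has remained undetermined for general $\mu$, and in particular for the classical Dirichlet space.

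Our approach is suggested by a recent paper of El-Fallah, Kellay and Mahzouli \cite{EKM}. They bound the local Dirichlet integral of outer distance functions point by point. Membership in $\cD(\mu)$ and in $\cM(\cD)$ is then read off from this single bound \cite[Theorem 4.1 and Lemma 5.1]{EKM}. We follow the same plan, with the solution of a B\'ezout equation in place of the distance function.

\subsection{A pointwise form of Treil's theorem}

For $0<\delta\le1$ we put $\ell=\ell(\delta):=\log(e/\delta)$. The following is our main result.

\begin{thm}\label{main}
There is an absolute constant $C$ with the following property. Let $0<\delta\le 1$, let $K=\exp(C\delta^{-1}\ell^2)$, and let $f,g\in H^\infty$ satisfy
\begin{equation}\label{corona}
\delta\le\max\big(|f(z)|,|g(z)|\big)\le1,\qquad z\in\D .
\end{equation}
Then there is $h\in H^\infty$ such that $F=f+hg$ has no zeros, and each of the three functions $\varphi=h,\ F,\ 1/F$ satisfies $\|\varphi\|_\infty\le K$ and
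\begin{equation}\label{pointwise}
\cD_\zeta(\varphi)\le K\big(\cD_\zeta(f)+\cD_\zeta(g)\big),\qquad \zeta\in\overline\D .
\end{equation}
\end{thm}

Without \eqref{pointwise} and the explicit value of $K$, this is Treil's theorem. The outline of the proof goes back to \cite{JMW,Tr}. One extends a logarithm of $f$ from the set where $g$ is small to the whole disc, and then restores analyticity by solving a $\db$-equation. The difficulty is that the argument of $f$ may be unbounded on that set, so a cut-off cannot be used. Treil overcomes this with a Carleson contour and a system of slits.

We use instead a vector field
\[
\rho\nabla u-u\nabla\rho,\qquad \rho=\log^+(2|g|/\delta),
\]
where $u$ is a Green potential on the set $\{\rho>0\}$. This field carries the zeros of $f$ to the circle without entering the set where $g$ is small. It is modelled on Doob's conditioning of Brownian motion by a positive harmonic function \cite{Do}. Its divergence and its curl are both quadratic in first derivatives. This makes Wolff's method for the $\db$-equation \cite[Chapter VIII]{Ga} applicable, and allows us to keep track of local Dirichlet integrals throughout.

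\subsection{Stable rank of multiplier algebras}

Integrating \eqref{pointwise} answers the question raised above, with bounds that do not depend on the measure.

\begin{thm}\label{rank}
For every finite positive Borel measure $\mu$ on $\overline\D$, the algebra $\cM(\cD(\mu))$ has stable rank one. In particular, so does the multiplier algebra of the Dirichlet space.

More precisely, if $\|f\|_\cM,\|g\|_\cM\le1$ and $\max(|f|,|g|)\ge\delta$ on $\D$, then there is a multiplier $h$ with
\begin{equation}\label{normbound}
\max\big(\|h\|_\cM,\ \|f+hg\|_\cM,\ \|(f+hg)^{-1}\|_\cM\big)\le\exp(C\delta^{-1}\ell^2),
\end{equation}
where $C$ is an absolute constant.
\end{thm}

The same argument applies to other algebras, whose definitions are recalled in Section~\ref{sec:mult}.

\begin{cor}\label{others}
The algebras $\cD(\mu)\cap H^\infty$, $\mathrm{VMOA}\cap H^\infty$ and $Q_s\cap H^\infty$, $0<s<1$, have stable rank one.
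\end{cor}

\subsection{Growth of the constants}

Let $K_\mu(\delta)$ be the infimum of the numbers that can replace the right-hand side of \eqref{normbound} for all admissible $f$ and $g$. The factor $\delta^{-1}$ in the exponent cannot be replaced by a smaller power of $1/\delta$, even for $H^\infty$, which is the case $\mu=0$.

\begin{thm}\label{sharp}
For every $\mu$ there are $c_\mu,\delta_\mu>0$ such that
\[
c_\mu\,\delta^{-1}\ell^{-3/2}\le\log K_\mu(\delta)\le C\,\delta^{-1}\ell^{2},\qquad 0<\delta\le\delta_\mu .
\]
\end{thm}

Section~\ref{sec:prelim} expresses the local Dirichlet integral as a Green potential and solves the $\db$-equation with control of this potential. Section~\ref{sec:log} contains the construction of the logarithm and the proof of Theorem~\ref{main}. In Section~\ref{sec:mult} we pass to multipliers and prove the remaining statements.

\medskip
\paragraph{Notation.} The symbol $A\lesssim B$ stands for $A\le CB$ with an absolute constant $C$, and $A\asymp B$ for $A\lesssim B\lesssim A$. Area measure is denoted by $dA$, and $\partial=\frac12(\partial_x-i\partial_y)$, $\db=\frac12(\partial_x+i\partial_y)$. Derivatives of Sobolev functions are distributional, and inequalities involving them hold almost everywhere.

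\section{Green potentials and the local Dirichlet integral}\label{sec:prelim}

The Green potential of a measurable function $X\ge0$ on $\D$ is
\[
\cG[X](z):=\frac1{2\pi}\int_\D\log\Big|\frac{1-\bar wz}{z-w}\Big|\,X(w)\,dA(w),\qquad z\in\D .
\]
It is superharmonic if $X\in L^1(\D)$. If $X\in L^2(\D)$, it is the solution in $W_0^{1,2}(\D)$ of $-\Delta w=X$. Write $P$ for the Poisson integral. For a subharmonic function $S\in C^2(\overline\D)$, Green's formula gives
\begin{equation}\label{osc}
\cG[\Delta S]=P[S]-S\le\max S-\min S .
\end{equation}
For $f\in H^2$, the Littlewood--Paley identity gives
\begin{equation}\label{LP}
(1-|z|^2)\,\cD_z(f)=P[|f|^2](z)-|f(z)|^2=4\,\cG[|f'|^2](z),\qquad z\in\D .
\end{equation}

\subsection{Two basic estimates}

The first lemma is well known, see \cite{RS}. It reduces \eqref{pointwise} to interior points.

\begin{lem}\label{radial}
If $f\in H^2$ and $\zeta\in\T$, then $\cD_\zeta(f)=\lim_{r\to1}\cD_{r\zeta}(f)$. If this number is finite, then $f$ has a radial limit $f(\zeta)$, and $f=f(\zeta)+(z-\zeta)q$ with $q\in H^2$ and $\|q\|_{H^2}^2=\cD_\zeta(f)$.
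\end{lem}

\begin{proof}
For $\xi\in\T$ we have $|\xi-r\zeta|^2\ge r|\xi-\zeta|^2$, so $\limsup_{r\to1}\cD_{r\zeta}(f)\le\cD_\zeta(f)$.

Suppose that $\lambda=\liminf_{r\to 1}\cD_{r\zeta}(f)$ is finite. The functions $q_r=(f-f(r\zeta))/(z-r\zeta)$ satisfy $\|q_r\|_{H^2}^2=\cD_{r\zeta}(f)$. Along a suitable sequence they converge weakly to some $q$ with $\|q\|_{H^2}^2\le\lambda$. Then $f=c+(z-\zeta)q$ for a constant $c$, whence $\cD_\zeta(f)\le\|q\|_{H^2}^2\le\lambda\le\cD_\zeta(f)$. Finally, $c$ is the radial limit of $f$ because $(1-r)q(r\zeta)\to0$.
\end{proof}

The second lemma is an energy inequality. No regularity of the open set is needed.

\begin{lem}\label{energy}
Let $O\subset\D$ be open, let $X\in L^2(O)$, and let $N\in W^{1,2}_0(O)$ be the weak solution of $-\Delta N=X$ in $O$. Extend $X$ and $N$ by zero. If $\cG[|X|]\le M$ on $\D$, then
\[
|N|\le M\qquad\text{and}\qquad \cG[|\nabla N|^2]\le M\,\cG[|X|]\quad\text{on }\D .
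\]
\end{lem}

\begin{proof}
The weak maximum principle in $O$, applied to $\re(e^{i\theta}N)-\cG[|X|]$ for rational $\theta$, gives $|N|\le\cG[|X|]\le M$.

Let $0\le\eta\in C_c^\infty(\D)$ and put $\psi=\cG[\eta]$. This function is nonnegative and smooth on $\overline\D$. Test the equation against $\overline N\psi\in W_0^{1,2}(O)$ and take real parts:
\[
\int_\D|\nabla N|^2\psi\,dA+\frac12\int_\D\nabla|N|^2\cdot\nabla\psi\,dA=\re\int_\D X\overline N\psi\,dA\le M\int_\D|X|\psi\,dA .
\]
Since $|N|^2\in W^{1,2}_0(\D)$, the second integral on the left equals $\int|N|^2\eta\,dA\ge0$. By Fubini's theorem,
\[
\int_\D\eta\,\cG[|\nabla N|^2]\,dA\le M\int_\D\eta\,\cG[|X|]\,dA .
\]
So the asserted inequality holds almost everywhere. Both of its sides are superharmonic, and averaging over small discs shows that it holds everywhere.
\end{proof}

\subsection{Bounded solutions of the $\db$-equation}

Let $P_+$ be the orthogonal projection of $L^2(\T)$ onto $H^2$, and let $P_-=I-P_+$. For $U\in L^\infty(\T)$ and $p\in H^2$ put $T_Up=P_+(Up)$ and $H_Up=P_-(Up)$. We use two classical theorems; see \cite{Pe} and \cite[Chapter VI]{Ga}.
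\begin{itemize}
\item (Nehari) $\|H_U\|=\min\{\|U-k\|_\infty: k\in H^\infty\}$.
\item (Fefferman) There is an absolute constant $C_0$ with the following property. If $A\in H^2$ and $\cG[|A'|^2]\le M^2$ on $\D$, then there is $\psi\in L^\infty(\T)$ with $\overline A-\psi\in H^2$ and $\|\psi\|_\infty\le C_0M$.
\end{itemize}
We need a version of the second theorem with pointwise control. Its proof combines two known ideas: the unimodular functions of Adamyan, Arov and Krein \cite{AAK}, and the principle of Peller and Khrushchev \cite{PK} that the antianalytic part of such a function controls its analytic part.

\begin{lem}\label{completion}
Let $A\in H^2$ and suppose that $\cG[|A'|^2]\le M^2$ on $\D$, where $M>0$. Then there is $B\in H^2$ such that, on $\D$,
\[
|\overline A-B|\le2C_0M\qquad\text{and}\qquad\cG[|B'|^2]\le6\,\cG[|A'|^2].
\]
\end{lem}

\begin{proof}
By homogeneity we may assume that $2C_0M=1$. Choose $\psi$ with $\overline A-\psi\in H^2$ and $\|\psi\|_\infty\le1/2$. The set $\{U\in\psi+H^\infty:\|U\|_\infty\le1\}$ is weak-$*$ compact. Let $U$ be an element of it that maximizes $\re\int U\,dm$. Then $\|H_U\|=\|H_\psi\|\le1/2$. Moreover $\dist(U,zH^\infty)=1$. Indeed, if $\|U+zk\|_\infty<1$ with $k\in H^\infty$, then $U+zk+\varepsilon$ contradicts maximality for small $\varepsilon>0$. Thus $\|H_{\bar zU}\|=1$.

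For $p\in H^2$ we have
\[
\|H_{\bar zU}p\|^2=\|H_Up\|^2+|\langle Up,1\rangle|^2 .
\]
So $H_{\bar zU}^*H_{\bar zU}$ has norm $1$ and is a rank-one perturbation of an operator of norm at most $1/4$. Hence $1$ is an eigenvalue, and there is $p\neq0$ with $\|P_-(\bar zUp)\|=\|p\|$. As $p\ne0$ almost everywhere, this forces $|U|=1$ almost everywhere and $Up=\bar k$ for some $k\in H^2$.

Since $U$ is unimodular,
\[
\|T_Uq\|^2=\|q\|^2-\|H_Uq\|^2\ge\tfrac34\|q\|^2,\qquad q\in H^2 .
\]
In particular $\overline{k(0)}=T_Up\neq0$. If $q$ is a polynomial, then $T_U(qp)=P_+(q\bar k)$ is a polynomial of the same degree. The range of $T_U$ therefore contains all polynomials, and $T_U$ is invertible. It follows that its adjoint $T_{\overline U}$ satisfies the same lower bound, that is, $\|H_{\overline U}\|\le1/2$. Choose $\eta\in H^\infty$ with $\|\overline U-\eta\|_\infty\le1/2$.

Put $B=\overline A-U\in H^2$. The harmonic function $\overline A-B=P[U]$ is bounded by $1$. It remains to compare the potentials at a point $z\in\D$. Composition with an automorphism of $\D$ preserves the relations $U=\overline A-B$, $|U|=1$ and $\|\overline U-\eta\|_\infty\le1/2$. So we may take $z=0$. Write
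\[
U=c+\bar a-b,\qquad a=A-A(0),\quad b=B-B(0),\quad |c|\le1 .
\]
Multiplying by $\overline U$ gives $\overline Ub=c\overline U+\overline U\bar a-1$. Let $\Pi$ be the orthogonal projection onto $zH^2$. Since $\Pi\overline U=a$, we get $\|\Pi(\overline Ub)\|\le2\|a\|$. Since $\eta b\in zH^2$, we also have $\|(I-\Pi)(\overline Ub)\|\le\|b\|/2$. Therefore
\[
\|b\|^2=\|\overline Ub\|^2\le4\|a\|^2+\tfrac14\|b\|^2 ,
\]
and $\|b\|^2\le6\|a\|^2$. By \eqref{LP}, this is the required inequality at $0$.
\end{proof}

We deduce a form of Wolff's lemma which records the size of the gradient.

\begin{lem}\label{dbar}
Let $Y\in L^2(\D)$ with $\partial Y\in L^2(\D)$. Suppose that $\cG[|\partial Y|]\le M$ and $\cG[|Y|^2]\le M^2$ on $\D$, where $M>0$. Then there is $v\in W^{1,2}_{\mathrm{loc}}(\D)$ such that
\[
\db v=Y,\qquad |v|\lesssim M,\qquad \cG[|\partial v|^2]\lesssim\cG[|Y|^2]+M\,\cG[|\partial Y|].
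\]
\end{lem}

\begin{proof}
Let $N\in W_0^{1,2}(\D)$ solve $\Delta N=4\,\partial Y$. By Lemma~\ref{energy}, $|N|\lesssim M$ and $\cG[|\nabla N|^2]\lesssim M\cG[|\partial Y|]$. Since $\partial(Y-\db N)=0$, we can write $Y-\db N=\overline{A'}$ with $A$ holomorphic. Here $A'\in L^2(\D)$, so $A\in H^2$, and
\[
\cG[|A'|^2]\lesssim\cG[|Y|^2]+M\cG[|\partial Y|]\lesssim M^2 .
\]
Take $B$ from Lemma~\ref{completion} and put $v=N+\overline A-B$. Then $\db v=Y$ and $\partial v=\partial N-B'$, and the estimates follow.
\end{proof}

\section{Extension of the logarithm}\label{sec:log}

Until the last step of this section, $f$ and $g$ are holomorphic in a neighbourhood of $\overline\D$ and satisfy \eqref{corona}, and $g\not\equiv0$. We put
\[
\Phi:=\cG[|f'|^2+|g'|^2].
\]

\subsection{Removing the zeros of $f$}

Fix a smooth subharmonic function $s_0$ on $\C$ with $s_0(w)=\log|w|$ for $|w|\ge1$, for instance a radial mollification of $\log|w|$. Define
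\[
S:=\log\delta+s_0(f/\delta),\qquad \sigma:=\Delta S=\delta^{-2}(\Delta s_0)(f/\delta)\,|f'|^2\ge0 .
\]
Where $|f|\ge\delta$, we have $S=\log|f|$ and $\sigma=0$. By \eqref{corona}, this is the case wherever $|g|<\delta$. From the definition and \eqref{osc},
\begin{equation}\label{Sest}
|S|\lesssim\ell,\qquad|\nabla S|\lesssim\delta^{-1}|f'|,\qquad\cG[\sigma]\lesssim\min(\ell,\delta^{-2}\Phi).
\end{equation}

Next let
\[
O:=\{z\in\D:|g(z)|>\delta/2\},\qquad\rho:=\log^+(2|g|/\delta).
\]
The function $\rho$ is Lipschitz on $\overline\D$ and vanishes on $\D\setminus O$. On $O$ it is harmonic, with $|\nabla\rho|=|g'|/|g|$. Also $\rho\le\ell$ everywhere, and $\rho\ge\log2$ wherever $\sigma\neq0$. Let $u\in W_0^{1,2}(O)$ be the real weak solution of
\begin{equation}\label{ueq}
-\Delta u=\sigma/\rho\quad\text{in }O,
\end{equation}
extended by zero to $\D$. If $O$ is empty, we take $u=0$. By Lemma~\ref{energy} and \eqref{Sest},
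\begin{equation}\label{uest}
|u|\lesssim\ell,\qquad\cG[|\nabla u|^2]\lesssim\ell\,\cG[\sigma].
\end{equation}

The following lemma is the central step. It provides a single-valued substitute for the argument of $f$.

\begin{lem}\label{flow}
There is a real function $\Theta\in W^{1,2}(\D)$ such that $L_0:=S+i\Theta$ satisfies
\begin{align}
\db L_0&=u\,\db\rho-\rho\,\db u,\label{dbL}\\
\Delta L_0&=\sigma+2i\,(\rho_yu_x-\rho_xu_y),\label{lapL}\\
|\nabla\Theta|&\le|\nabla S|+\rho|\nabla u|+|u||\nabla\rho|.\label{gradL}
\end{align}
\end{lem}

\begin{proof}
Put $J=(J_1,J_2):=\rho\nabla u-u\nabla\rho$, a vector field in $L^2(\D)$. Let $\psi\in C_c^\infty(\D)$. The function $\rho\psi$ is Lipschitz and vanishes on $\partial O$, so it belongs to $W_0^{1,2}(O)$. By \eqref{ueq},
\[
\int_\D\nabla u\cdot\nabla(\rho\psi)\,dA=\int_\D\sigma\psi\,dA .
\]
On the other hand, $u\psi\in W_0^{1,2}(O)$, while $\rho\in W^{1,2}(O)$ is harmonic in $O$. Hence
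\[
\int_\D\nabla\rho\cdot\nabla(u\psi)\,dA=0 .
\]
Subtracting, we get $\int J\cdot\nabla\psi\,dA=\int\sigma\psi\,dA$. This says that $\operatorname{div}J=-\sigma$ in the whole disc.

The field $\nabla S+J$ is thus square integrable and divergence free. Since $\D$ is simply connected, there is a real $\Theta\in W^{1,2}(\D)$ with
\[
\Theta_y=S_x+J_1,\qquad\Theta_x=-S_y-J_2 .
\]
This gives \eqref{gradL}. It also gives
\[
2\,\db L_0=(S_x-\Theta_y)+i(S_y+\Theta_x)=-(J_1+iJ_2),
\]
which is \eqref{dbL}. Finally,
\[
\Delta\Theta=\partial_yJ_1-\partial_xJ_2=2(\rho_yu_x-\rho_xu_y).
\]
The last identity is immediate for smooth $\rho$ and $u$, and extends to $\rho,u\in W^{1,2}(\D)$ by approximation. This proves \eqref{lapL}.
\end{proof}

\subsection{Estimates for the extension}

We now adjust the constants of integration on the set where $g$ is small, and divide $\db L_0$ by $g$. Let
\[
\Omega:=\{z\in\D:|g(z)|<\delta/4\},\qquad\Psi:=\min(\ell^2,\delta^{-2}\ell\,\Phi).
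\]

\begin{prop}\label{extension}
There are $L\in W^{1,2}(\D)$ and $Y\in L^2(\D)$, with $\partial Y\in L^2(\D)$, such that:
\begin{enumerate}
\item $|\re L|\lesssim\ell$ and $\db L=gY$ on $\D$;
\item on $\Omega$ we have $Y=0$, $L$ is holomorphic, and $e^L=f$;
\item $\cG[|\nabla L|^2]\lesssim\delta^{-2}\ell^3\,\Phi$;
\item $\cG[|\partial Y|]\lesssim\delta^{-1}\Psi$ and $\cG[|Y|^2]\lesssim\delta^{-2}\ell\,\Psi$.
\end{enumerate}
\end{prop}

\begin{proof}
On the open set $\Omega'=\{|g|<\delta/2\}$ both $\rho$ and $u$ vanish. By \eqref{dbL}, $L_0$ is holomorphic there, and its real part is $\log|f|$. Hence $e^{L_0}=fe^{i\kappa}$ on $\Omega'$, where $\kappa:\Omega'\to[-\pi,\pi)$ is constant on each component.

Fix a real function $\chi_0\in C_c^\infty(\{|w|<1/2\})$ with $\chi_0=1$ for $|w|\le1/4$. Put $\chi=\kappa\,\chi_0(g/\delta)$ on $\Omega'$, and $\chi=0$ elsewhere. Then $\chi$ is smooth on $\D$. Its derivatives vanish outside $\{\delta/4\le|g|<\delta/2\}$, and
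\begin{equation}\label{chi}
|\nabla\chi|\lesssim\delta^{-1}|g'|,\qquad|\Delta\chi|\lesssim\delta^{-2}|g'|^2 .
\end{equation}
Define
\[
L:=L_0-i\chi,\qquad Y:=\gamma\,\db L,\qquad\text{where }\ \gamma:=\frac{1-\chi_0(4g/\delta)}{g}.
\]
The function $\gamma$, taken to be $0$ at the zeros of $g$, is smooth on $\overline\D$. It equals $1/g$ where $|g|>\delta/8$. On $\Omega$ we have $\chi=\kappa$, so $L$ is holomorphic there and $e^L=f$. As $\re L=S$, assertions (1) and (2) follow.

By \eqref{Sest}, \eqref{uest}, \eqref{gradL} and \eqref{chi},
\[
|\nabla L|\lesssim\delta^{-1}|f'|+\delta^{-1}\ell\,|g'|+\ell\,|\nabla u| .
\]
Since $\cG[|\nabla u|^2]\lesssim\delta^{-2}\ell\,\Phi$, this gives (3).

We turn to (4). Since $\nabla\rho$ is bounded, \eqref{lapL} shows that $\Delta L\in L^2(\D)$. Therefore
\[
\partial Y=\tfrac14\gamma\,\Delta L+\partial\gamma\,\db L\in L^2(\D).
\]
Both $Y$ and $\partial Y$ vanish on $\Omega$, while
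\begin{equation}\label{Yform}
Y=\frac{\db L}{g},\qquad\partial Y=\frac{\Delta L}{4g}-\frac{g'}{g}\,Y\qquad\text{on }\D\setminus\Omega .
\end{equation}
Define $\tau\ge0$ by
\[
\tau^2:=\frac{\delta\,|g'|^2}{(\delta^2+|g|^2)^{3/2}}=\Delta\log\Big(\delta+\sqrt{\delta^2+|g|^2}\Big).
\]
From \eqref{osc} and the inequality $\tau\le\delta^{-1}|g'|$ we get
\begin{equation}\label{tau}
\cG[\tau^2]\lesssim\min(\ell,\delta^{-2}\Phi).
\end{equation}
On $\D\setminus\Omega$ put $t=(|g|/\delta)^{1/2}$, so that $t\ge1/2$. On this set,
\[
\frac{|g'|}{|g|}\asymp t\tau,\qquad\rho\lesssim t,\qquad|\nabla\rho|\lesssim t\tau,\qquad|\nabla\chi|\lesssim\tau,\qquad|\Delta\chi|\lesssim\tau^2 .
\]
With \eqref{uest}, \eqref{dbL} and \eqref{lapL}, this yields
\[
|\db L|\lesssim t\,(\ell\tau+|\nabla u|),\qquad|\Delta L|\lesssim\sigma+t\tau|\nabla u|+\tau^2 .
\]
Substitute these bounds and $|g|=\delta t^2$ in \eqref{Yform}. We obtain
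\[
|Y|\lesssim\delta^{-1}t^{-1}(\ell\tau+|\nabla u|),\qquad|\partial Y|\lesssim\delta^{-1}(\sigma+\tau|\nabla u|+\ell\tau^2).
\]
Let $X=\sigma+\ell\tau^2+\ell^{-1}|\nabla u|^2$. We have shown that, on all of $\D$,
\[
|Y|^2\lesssim\delta^{-2}\ell X,\qquad|\partial Y|\lesssim\delta^{-1}X .
\]
By \eqref{uest}, \eqref{Sest} and \eqref{tau}, $\cG[X]\lesssim\cG[\sigma]+\ell\,\cG[\tau^2]\lesssim\Psi$. This proves (4).
\end{proof}

\subsection{Proof of Theorem \ref{main}}

If $g\equiv0$, then $|f|\ge\delta$ and we take $h=0$. The conclusion follows from \eqref{LP}, Lemma~\ref{radial} and the inequality $|(1/f)'|\le\delta^{-2}|f'|$. So assume that $g\not\equiv0$.

Suppose first that $f$ and $g$ are holomorphic near $\overline\D$, and take $L$ and $Y$ from Proposition~\ref{extension}. Since $\Psi\le\ell^2$, Lemma~\ref{dbar} applies with $M=C_1\delta^{-1}\ell^2$, for an absolute constant $C_1\ge1$. It provides $v$ with
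\begin{equation}\label{vest}
\db v=Y,\qquad|v|\lesssim M,\qquad\cG[|\partial v|^2]\lesssim\delta^{-2}\ell^2\Psi\le\delta^{-4}\ell^3\Phi .
\end{equation}
Below, $C$ denotes absolute constants that may change from line to line. Note that $\delta^{-1}$, $\ell$ and $M$ are all at most $e^M$.

The function $\Lambda:=L-gv$ satisfies $\db\Lambda=0$, so it is holomorphic in $\D$. Moreover $|\re\Lambda|\lesssim M$. Put
\[
F:=e^\Lambda,\qquad h:=\frac{F-f}{g}.
\]
Then $e^{-CM}\le|F|\le e^{CM}$. On $\Omega$, the function $v$ is holomorphic and $F=fe^{-gv}$, so that
\begin{equation}\label{hform}
h=-fv\int_0^1e^{-\lambda gv}\,d\lambda\qquad\text{on }\Omega .
\end{equation}
Off $\Omega$ we have $|g|\ge\delta/4$. Hence $h$ is holomorphic in $\D$, $|h|\le e^{CM}$, and $F=f+hg$.

To estimate derivatives, let
\[
Z:=|f'|+|g'|+|\nabla L|+|\partial v| .
\]
From $\Lambda'=\partial L-g'v-g\,\partial v$ we get $|F'|+|(1/F)'|\le e^{CM}Z$. We also have $|h'|\le e^{CM}Z$. On $\Omega$ this follows by differentiating \eqref{hform}, and off $\Omega$ it follows from $h'=(F'-f'-hg')/g$. By \eqref{vest} and Proposition~\ref{extension}(3), $\cG[Z^2]\le e^{CM}\Phi$. Therefore
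\begin{equation}\label{final}
\|\varphi\|_\infty\le e^{CM},\qquad\cG[|\varphi'|^2]\le e^{CM}\,\cG[|f'|^2+|g'|^2],\qquad\varphi=h,\ F,\ 1/F .
\end{equation}

For general $f$ and $g$, apply this to the dilations $f_r(z)=f(rz)$ and $g_r(z)=g(rz)$, which satisfy \eqref{corona}. The resulting functions $h_r$ are uniformly bounded. Along a sequence $r\to1$ they converge locally uniformly to some $h$, and $F=f+hg$ satisfies $e^{-CM}\le|F|\le e^{CM}$. Since $f_r\to f$ and $g_r\to g$ in $H^2$, formula \eqref{LP} shows that $\cG[|f_r'|^2+|g_r'|^2]\to\cG[|f'|^2+|g'|^2]$ at each point of $\D$. By Fatou's lemma, \eqref{final} holds in the limit.

By \eqref{LP}, this is \eqref{pointwise} for $\zeta\in\D$. Lemma~\ref{radial} extends it to $\zeta\in\T$. \qed

\section{Multipliers of $\cD(\mu)$}\label{sec:mult}

\subsection{From local Dirichlet integrals to multipliers}

The following standard inequalities underlie \cite[Lemma 5.1]{EKM}, where they appear in integrated form for $\mu=m$. We use the convention $0\cdot\infty=0$.

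\begin{lem}\label{product}
Let $\varphi\in H^\infty$, $p\in H^2$ and $\zeta\in\overline\D$. If $\cD_\zeta(p)<\infty$, then
\begin{align}
\cD_\zeta(\varphi p)&\le2\|\varphi\|_\infty^2\cD_\zeta(p)+2|p(\zeta)|^2\cD_\zeta(\varphi),\label{prod1}\\
|p(\zeta)|^2\cD_\zeta(\varphi)&\le2\|\varphi\|_\infty^2\cD_\zeta(p)+2\cD_\zeta(\varphi p).\label{prod2}
\end{align}
\end{lem}

\begin{proof}
Taking $c=0$ in the definition gives $\cD_\zeta\big(\varphi(p-p(\zeta))\big)\le\|\varphi\|_\infty^2\cD_\zeta(p)$. Now write $\varphi p=\varphi(p-p(\zeta))+p(\zeta)\varphi$ and use the triangle inequality for $\cD_\zeta^{1/2}$.
\end{proof}

\subsection*{Proof of Theorem \ref{rank}}

Let $\|f\|_\cM,\|g\|_\cM\le1$ and $\max(|f|,|g|)\ge\delta$. Then \eqref{corona} holds. Let $h$, $F$ and $K$ be given by Theorem~\ref{main}, and let $p\in\cD(\mu)$. We have $\cD_\zeta(p)<\infty$ for $\mu$-almost every $\zeta$. Applying \eqref{prod2} to $f$ and to $g$, we get
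\[
\int_{\overline\D}|p(\zeta)|^2\big(\cD_\zeta(f)+\cD_\zeta(g)\big)\,d\mu(\zeta)\le8\|p\|_\mu^2 .
\]
If $\varphi$ is one of $h$, $F$, $1/F$, then \eqref{prod1} and \eqref{pointwise} give
\[
\|\varphi p\|_\mu^2\le2K^2\|p\|_\mu^2+2\int_{\overline\D}|p(\zeta)|^2\cD_\zeta(\varphi)\,d\mu(\zeta)\le(2K^2+16K)\|p\|_\mu^2 .
\]
So $\varphi$ is a multiplier, and \eqref{normbound} holds after increasing $C$.

Finally, suppose that $af+bg=1$ in $\cM(\cD(\mu))$. Since $a$ and $b$ are bounded, $\max(|f|,|g|)$ is bounded away from zero. Dividing $f$ and $g$ by the same large constant brings us to the case just treated. Hence the stable rank is one. \qed

\subsection*{Proof of Corollary \ref{others}}

By Theorem~\ref{main} and the preceding paragraph, it suffices to check the following for each algebra $\cA$ in the list. If $f,g\in\cA$ and $\varphi\in H^\infty$ satisfies \eqref{pointwise}, then $\varphi\in\cA$.

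For $\cD(\mu)\cap H^\infty$, integrate \eqref{pointwise} against $\mu$. For $\mathrm{VMOA}\cap H^\infty$, recall that $\varphi\in\mathrm{VMOA}$ exactly when $(1-|z|^2)\cD_z(\varphi)\to0$ as $|z|\to1$. The space $Q_s$ is defined by the condition
\[
\sup_{a\in\D}\int_\D|\varphi'|^2\omega_a\,dA<\infty,\qquad\omega_a(z)=\Big(1-\Big|\frac{a-z}{1-\bar az}\Big|^2\Big)^s .
\]
The function $\omega_a$ is superharmonic, continuous on $\overline\D$ and zero on $\T$. So $\omega_a=\cG[X_a]$ with $X_a=-\Delta\omega_a\ge0$. By Fubini's theorem the integral above equals $\int\cG[|\varphi'|^2]X_a\,dA$, and we conclude by \eqref{LP} and \eqref{pointwise}. \qed

\subsection*{Proof of Theorem \ref{sharp}}

The upper bound is \eqref{normbound}. For the lower bound, we first estimate the multiplier norm of $z^n$. Evaluating $p=p(\zeta)+(z-\zeta)q$ at $0$ gives $|p(\zeta)|\le|p(0)|+\cD_\zeta(p)^{1/2}$. Hence $\cD(\mu)$ embeds continuously in $L^2(\mu)$. Since $\cD_\zeta(z^n)\le n$, inequality \eqref{prod1} provides a constant $c\ge3$, depending only on $\mu$, such that $\|z^n\|_\cM\le c\sqrt n/3$ for all $n\ge1$.

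For $n\ge2$, the functions
\[
f=\frac{1-2z}{c},\qquad g=\frac{z^n}{c\sqrt n}
\]
thus have multiplier norm at most $1$. Let $r=\frac12(1-\frac1n)$. If $|z|\le r$, then $|f(z)|\ge1/(cn)$. If $|z|\ge r$, then $|g(z)|\ge2^{-n-2}/(c\sqrt n)$. So
\[
\max(|f|,|g|)\ge\delta_n:=\frac{2^{-n-2}}{c\sqrt n}\quad\text{on }\D .
\]

Suppose that $h$ is holomorphic and that $F=f+hg$ satisfies $K^{-1}\le|F|\le K$. Write $F=e^\Lambda$. Since $F-f$ vanishes to order at least $n$ at the origin, the coefficient of $z^{n-1}$ in $\Lambda$ equals that in $\log(1-2z)$, namely $-2^{n-1}/(n-1)$. The modulus of this coefficient is at most $2\|\re\Lambda\|_\infty\le2\log K$. Therefore
\[
\log K_\mu(\delta_n)\ge\frac{2^{n-2}}{n-1}\ge\frac{1}{16\,c\,n^{3/2}\,\delta_n}.
\]
Now $n\lesssim\ell(\delta_n)$, $\delta_n\le3\delta_{n+1}$, and $K_\mu$ is nonincreasing. For $\delta\le\delta_2$, the result follows by choosing $n$ with $\delta_{n+1}<\delta\le\delta_n$. \qed

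\subsection{Remarks}

{\bf 1.} The function $h$ of Theorem~\ref{main} is constructed from $f$, $g$ and $\delta$ alone. One and the same $h$ therefore makes $f+hg$ invertible in every algebra $\cM(\cD(\mu))$ that contains $f$ and $g$.

\medskip
{\bf 2.} Let $\cA=\cM(\cD(\mu))$. By a standard argument, Theorem~\ref{rank} implies that every matrix in $SL_n(\cA)$ is a product of elementary matrices. Indeed, for $n\ge2$ its first column satisfies a relation $\sum_jb_ja_j=1$. Applying the theorem to the pair $(a_1,\sum_{j\ge2}b_ja_j)$, we can make $a_1$ invertible by row operations. Further row operations reduce the column to $(1,0,\dots,0)$. One then clears the first row and proceeds by induction on $n$.

\medskip
{\bf 3.} Theorem~\ref{sharp} shows that $\log\log K_\mu(\delta)\sim\log(1/\delta)$ as $\delta\to0$. We do not know the exact order of $\log K_\mu(\delta)$, even for $\mu=0$.

\end{document}
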